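# Braverman–Kazhdan kernels on real reductive groups

Claude

*Autonomous unpublished manuscript*

*We write the nonabelian Fourier kernel of Braverman and Kazhdan explicitly, for any real reductive group and any representation of its L-group, in terms of abelian kernels on maximal tori. For $\mathrm{GL}(n,\mathbb R)$ the answer is a sum of Hilbert transforms over factorizations of the characteristic polynomial into quadratic factors.*

## 1. Formulas for the kernels

**1.1. Problem.** The Fourier transform on $n\times n$ matrices over a local field is determined by the invariant function $\psi(\operatorname{tr}g)|\det g|^{n/2}$ on $\mathrm{GL}(n)$. By Godement and Jacquet [GJ], this function acts in irreducible representations by the standard $\gamma$-factor.

In 2000 Braverman and Kazhdan [BK] asked for its analog for a reductive group $G$ and a representation $\rho$ of the L-group. This is an invariant distribution acting by the $\gamma$-factor attached to $\rho$. It is a basic local ingredient of their approach to functional equations of automorphic L-functions. For a torus it is an explicit exponential integral. The problem is to build the kernel on $G$ from these integrals for the maximal tori of $G$, see [Ngô], [LN].

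**1.2. Known approaches.** a) Over finite fields the kernel is obtained by induction from a torus, see [CN], [Ch].

b) Over local fields it can be defined spectrally, see [Laf], [G+]. This gives existence, but no explicit formula. The spherical part was studied in [Ge], [Luo1].

c) Jiang, Luo and Zhang [JLZ] found the kernel for $\mathbb G_m\times\mathrm{Sp}(2n)$ and the standard $\rho$.

d) Ngô [Ngô] suggested patching the abelian kernels together. Lafforgue observed that this fails already in rank one. Luo and Ngô [LN] found the correct formula for $\mathrm{SL}(2)$ and $\mathrm{GL}(2)$ with arbitrary $\rho$. For general groups, the recent report [Luo2] describes the problem as open and announces conjectural formulas in preparation.

**1.3. Purposes of the paper.** We solve the problem over $\mathbb R$ for all $G$ and $\rho$ (Theorem 1.1). Complex groups are included, regarded as real groups. For $\mathrm{GL}(n,\mathbb R)$ we obtain a shorter formula in terms of characteristic polynomials (Theorem 1.2).

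The method comes from Neretin's calculation [Ner] of spectral projectors for $\mathrm{GL}(n,\mathbb C)/\mathrm{GL}(n,\mathbb R)$. He turns the polynomial Plancherel density into a differential Vandermonde. The remaining skew-symmetric sign is expanded over matchings, and after this all summations become one-dimensional. We apply the differential Vandermonde to the abelian kernels and expand the remaining factors over chambers or matchings.

Related expansions (two-structures) were used by Herb [He] for Fourier inversion of orbital integrals. The combinatorial identities that we need are essentially due to Schur, Macdonald, and Goresky–Kottwitz–MacPherson.

We do not treat $p$-adic fields. The kernel is obtained as a limit of convergent integrals in the sense of distributions, and we do not claim that the limit is locally integrable.

**1.4. Notation.** Let $G$ be the group of real points of a connected reductive group over $\mathbb R$, with a fixed Haar measure. Let $T$ be a maximal torus and $T^*$ its group of unitary characters. Denote by $R$ and $I$ the systems of real and imaginary roots of $T$.

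The centralizer $M$ of the split part of $T$ has root system $I$. Such Levi subgroups are called *cuspidal*; $M$ determines $T$ up to conjugation in $M$.

Fix a positive system $\Phi^+$ such that complex conjugation preserves $\Phi^+\setminus I$. It determines $R^+$ and $I^+$. Let $\delta$ be the half-sum of $I^+$. For $\chi\in T^*$ set
$$\lambda=d\chi+\delta,\qquad \lambda_\alpha=\langle\lambda,\alpha^\vee\rangle .$$

Let $\xi:{}^LT\to{}^LM\subset{}^LG$ be the standard embedding [Lan]. It sends $z\in\mathbb C^\times\subset W_{\mathbb R}$ to $(z/\bar z)^\delta\rtimes z$. It sends $j$ to $n\rtimes j$, where $n$ lies in the derived group of $\widehat M$ and represents the longest element of its Weyl group. Composing $\xi$ with the parameter of $\chi$, we get a parameter $\phi_\chi$ for $G$.

For $\beta\in R$, the parameter $\phi_\chi$ acts on the root line of $\beta^\vee$ in $\widehat{\mathfrak g}$ by a character of $\mathbb R^\times$,
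$$\eta_\beta=(\chi\circ\beta^\vee)\,\omega_\beta .$$
Here $\omega_\beta\in\{1,\operatorname{sgn}\}$ is the character by which $\xi(W_{\mathbb R})$ acts on this line.

**1.5. Multipliers.** A *multiplier* is a function $\mu$ on classes of bounded L-parameters. Set $\mu_T(\chi)=\mu(\phi_\chi)$. We call $\mu$ *moderate* if all $\mu_T$ are smooth and all their derivatives have polynomial growth. We call it *rapid* if all $\mu_T$ are Schwartz functions.

A moderate multiplier determines distributions on $G$ and on $T$:
$$\langle K_\mu,f\rangle=\int\mu(\phi_\pi)\operatorname{tr}\pi(f)\,d\pi,\qquad J_T=\int_{T^*}\mu_T(\chi)\,\chi\,d\chi. \tag{1.1}$$
Here $d\pi$ is the Plancherel measure. The measure $d\chi$ is dual to the Haar measure of $T$, which is normalized by Harish-Chandra's formula (3.2).

Let $\|\lambda\|$ be a Weyl-invariant Hermitian norm of the infinitesimal character. For $\varepsilon>0$ the multiplier $\mu e^{-\varepsilon\|\lambda\|^2}$ is rapid. Its kernel $J_T^\varepsilon$ is the convolution of $J_T$ with a Gaussian.

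**1.6. Abelian kernels.** Let $\psi(x)=e^{2\pi ix}$, and let $\rho$ be a finite-dimensional algebraic representation of $\widehat G\rtimes\mathrm{Gal}(\mathbb C/\mathbb R)$. The *Braverman–Kazhdan kernel*, in the unitary normalization, is $K_\mu$ for
$$\mu(\phi)=\gamma(\tfrac12,\rho\circ\phi,\psi). \tag{1.2}$$
The corresponding Fourier transform is $f\mapsto\int K_\mu(gh)f(h)\,dh$.

The weights of $\rho\circ\xi$ are cocharacters $y$ of $T$. A real weight gives a homomorphism $\mathbb R^\times\to T$. A pair of conjugate weights gives a homomorphism $z\mapsto y(z)\overline{y(z)}$ from $\mathbb C^\times$ to $T$. Taking all weights with multiplicities, we get an algebra $E=\mathbb C^a\times\mathbb R^b$ and a homomorphism $\rho_T:E^\times\to T$.

The action of $\xi(W_{\mathbb R})$ on the weight spaces gives a unitary character $\omega$ of $E^\times$. Then $\rho\circ\phi_\chi$ is the sum of the representations induced from the components of $\omega\cdot(\chi\circ\rho_T)$.

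The multiplier (1.2) is moderate, and its $J_T$ is the familiar abelian kernel of [BK], [Ngô], [LN]:
$$\langle J_T,f\rangle=i^a\lim_{\varepsilon\to+0}\int_{E^\times}f(\rho_T(e))\,\omega(e)^{-1}|e|^{1/2}\,\psi(\operatorname{tr}e)\exp\Bigl(-\varepsilon\sum_k e_k\bar e_k\Bigr)d^\times e. \tag{1.3}$$
Here $|e|=|\mathrm{Nm}\,e|$ and $d^\times e=de/|e|$, with $de$ self-dual. We verify this in Subsection 4.3.

**1.7. Differential Vandermonde and Cauchy integrals.** Let $\partial_\alpha$ be the invariant complex vector field on $T$ corresponding to $\alpha^\vee$. Set
$$F_T=\prod_{\alpha\in\Phi^+}\frac{\partial_\alpha+\langle\delta,\alpha^\vee\rangle}{2\pi i}\;J_T .$$

Let $t\in G$ be generic, i.e., strongly regular and outside a set of measure zero described in Subsection 3.3. There are finitely many cuspidal Levi subgroups $M$ containing $t$. We call $M$ *active* if $t$ lies in the product of the center of $M$ and the image of $M_{\mathrm{sc}}(\mathbb R)$.

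For an active $M$, choose its torus $T$ and an element $\tilde t\in T(\mathbb C)$ conjugate to $t$ under $M(\mathbb C)$. Set
$$Q=\{\alpha\in I:\ \alpha(\tilde t)\in\mathbb R_{>0}\}.$$
Then $\tilde t=t_0\exp X$, where $t_0\in T$ and $X$ lies in the real span of the coroots of $Q$.

Let $A$ be a base (a system of simple roots) of $Q$, and let $B$ be a base of $R$. Write $X=\sum_{\alpha\in A}X_\alpha\alpha^\vee$. For $\alpha\in A$ put $\omega_\alpha(s)=s^{\langle\delta,\alpha^\vee\rangle}$. Define
$$C_{A,B}F(\tilde t)=\int F\Bigl(\tilde t\prod_{\alpha\in A\cup B}\alpha^\vee(s_\alpha)\Bigr)\prod_{\alpha\in A\cup B}\frac{\omega_\alpha(s_\alpha)\,ds_\alpha}{2\pi i\,(s_\alpha-1)}. \tag{1.4}$$
For $\alpha\in A$ we integrate counterclockwise over the circle $|s_\alpha|=e^{-X_\alpha}$. For $\alpha\in B$ we integrate over $\mathbb R$, reading the denominator as $s_\alpha-1-i0$. On these contours the argument of $F$ lies in $T$. The number of integrations does not exceed the semisimple rank of $G$.

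We also need the following notation.

- $\sigma(A,X)=\prod\operatorname{sgn}\alpha(X)$, the product being over the positive system defined by $A$.
- $\sigma(B)$ is the sign of the Weyl group element carrying the base of $R^+$ to $B$.
- $q(Q)=(|Q^+|+\operatorname{rk}Q)/2$, and $2q(M)$ is the dimension of the Riemannian symmetric space of $M_{\mathrm{sc}}(\mathbb R)$.
- $\Delta_I=\prod_{\alpha\in I^+}(1-\alpha^{-1})$, and $D_{G/M}(t)=\det(1-\operatorname{Ad}t)|_{\mathfrak g/\mathfrak m}$.

**1.8. The general formula.**

**Theorem 1.1.** *a) For a rapid multiplier, $K_\mu$ is a locally integrable function, and for generic $t$*
$$K_\mu(t)=\sum_{M\ \mathrm{active}}\frac{(-1)^{q(M)+q(Q)}\;i^{|I^+|}}{\Delta_I(\tilde t)\,|D_{G/M}(t)|^{1/2}}\sum_{A,B}\sigma(A,X)\,\sigma(B)\;C_{A,B}F_T(\tilde t). \tag{1.5}$$

*b) For a moderate multiplier, $K_\mu$ is the limit in the sense of distributions, as $\varepsilon\to+0$, of the functions (1.5) formed from $J^\varepsilon_T$. In particular, this gives the Braverman–Kazhdan kernel, with $J_T$ as in (1.3).*

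The transformation (1.5) does not depend on $\rho$. If the torus containing $t$ has no real roots, then (1.5) has one term and contains no integrals.

**1.9. The group $\mathrm{GL}(n,\mathbb R)$.** The maximal tori are $T_r=(\mathbb C^\times)^r\times(\mathbb R^\times)^{n-2r}$. We write an element of $T_r$ as its list of eigenvalues
$$x=(x_1,\dots,x_n)=(z_1,\bar z_1,\dots,z_r,\bar z_r,x_{2r+1},\dots,x_n).$$

For this group we use the customary parametrization $\phi_\chi=\bigoplus_j\operatorname{Ind}\chi_j\oplus\bigoplus_a\eta_a$, where $\chi_j$ and $\eta_a$ are the components of $\chi$. It differs from that of Subsection 1.4 by a fixed character, and now $\lambda=d\chi$. Let $J_r$ be the kernel (1.1) on $T_r$. For $dg=|\det g|^{-n}\prod dg_{ab}$, the measure on $T_r$ is $d^\times x$.

Let $V(x)=\prod_{a<b}(x_a-x_b)$. For the polynomial $P(Z)=\prod(Z-x_a)$ set
$$N(P)=i^{-r}\,\frac{|x_1\cdots x_n|^{(n-1)/2}}{V(x)}\;V\Bigl(\frac{x_1\partial_{x_1}}{2\pi i},\dots,\frac{x_n\partial_{x_n}}{2\pi i}\Bigr)J_r(x). \tag{1.6}$$
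This does not depend on the ordering of the roots. Thus $N$ is a single function on real monic polynomials with distinct nonzero roots.

Let $m=[n/2]$. Consider unordered factorizations $P=P_1\cdots P_mL$, where the $P_j$ are real monic quadratic polynomials. The factor $L$ is linear for odd $n$ and is absent for even $n$. Denote by $\operatorname{Res}$ the product of the resultants of all pairs of factors.

Let $\Psi(y,d)$ be a function of a quadratic polynomial $Z^2-yZ+d$. If $y^2<4d$, set $\mathcal H\Psi=\Psi$. If $y^2>4d$, set
$$\mathcal H\Psi(y,d)=\frac1{\pi i}\,\mathrm{p.v.}\!\int_{\mathbb R}\frac{w_d(y')}{w_d(y)}\,\frac{\Psi(y',d)\,dy'}{y'-y}. \tag{1.7}$$
Here $w_d=1$ for $d<0$. For $d>0$ we take $w_d(y)=\sqrt{y^2-4d}$, with the branch that is holomorphic in the upper half-plane and asymptotic to $y$. Let $\mathcal H_j$ be this operator acting on the factor $P_j$.

**Theorem 1.2.** *Let $\mu$ be rapid, and let $g\in\mathrm{GL}(n,\mathbb R)$ have characteristic polynomial $P$ with distinct roots. Then*
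$$K_\mu(g)=\sum_{P=P_1\cdots P_mL}\frac1{|\operatorname{Res}|}\;\mathcal H_1\cdots\mathcal H_m\bigl[\operatorname{Res}\cdot N(P_1\cdots P_mL)\bigr]. \tag{1.8}$$
*For moderate $\mu$, in particular for (1.2), the kernel is the limit of these functions as in Theorem 1.1.b.*

**1.10. A check.** This subsection is not used in the proofs. For the standard $\rho$ we have $J_r=i^r\psi(\operatorname{tr}x)|\det x|^{1/2}$. Since $V(x\partial)=\det(x_a^{n-b}\partial_{x_a}^{n-b})$, we get $N=\psi(\operatorname{tr}x)|\det x|^{n/2}$.

The function $\operatorname{Res}\cdot N$ is a polynomial in the traces $y_j$ times $e^{2\pi i\sum y_j}$. So it is fixed by every $\mathcal H_j$, the integrals being understood as oscillatory ones.

A factorization of $P$ is a matching of its real roots, and $\operatorname{sgn}\operatorname{Res}$ is the parity of this matching. The sum of the parities is $1$, see [Ner], §2. Hence (1.8) returns the Godement–Jacquet kernel, with the correct constant.

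**1.11. Structure of the paper.** Section 2 contains the identities that separate variables. Section 3 lists the facts on characters that we use. The theorems are proved in Section 4.

## 2. Skew-symmetric sums over chambers and matchings

**2.1. Products of tangents.** Let $R$ be a reduced root system, and let $u$ be a generic homomorphism from its coroot lattice to $\mathbb C^\times$. Write $u_\beta=u(\beta^\vee)$.

**Lemma 2.1.**
$$\prod_{\beta\in R^+}\frac{u_\beta-1}{u_\beta+1}=\sum_B\sigma(B)\prod_{\beta\in B}\frac1{1+u_\beta^{-1}}. \tag{2.1}$$

This is a specialization of an identity of Macdonald [Mac1]. We recall the argument.

*Proof.* We work with formal exponentials. Multiply both sides by the Weyl-invariant expression $\prod_{\beta>0}(e^{\beta^\vee/2}+e^{-\beta^\vee/2})$. The left side becomes the Weyl denominator. The right side becomes the skew-symmetrization of $\sum_Se^{\varrho-\langle S\rangle}$. Here $\varrho$ is the half-sum of the positive coroots, $S$ ranges over sets of non-simple positive coroots, and $\langle S\rangle$ is the sum of $S$.

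Only regular exponents contribute. If $\varrho-\langle S\rangle$ is regular, some $w$ makes it strictly dominant. The result has the form $\varrho-\langle S'\rangle$ for a set $S'$ of positive coroots. Then $-\langle S'\rangle$ is dominant, so $S'$ is empty.

Hence, reversing the signs of the elements of $S$ in the positive system produces a positive system. It contains all the simple coroots, so $S$ is empty. The right side is therefore also the Weyl denominator. $\square$

**2.2. Matchings.** A *matching* $\zeta$ of an ordered finite set is a partition into pairs, with one singleton if the cardinality is odd. List the pairs $a<b$ one after another, with the singleton last, and let $(-1)^\zeta$ be the sign of this permutation.

In type A we can replace (2.1) by Schur's Pfaffian identity ([Mac2], III.8):
$$\prod_{a<b}\frac{u_a-u_b}{u_a+u_b}=\sum_\zeta(-1)^\zeta\prod_{\{a<b\}\in\zeta}\frac{u_a-u_b}{u_a+u_b}. \tag{2.2}$$
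The odd case follows from the even one by setting the last variable to zero.

When the $u_a$ have very different magnitudes, (2.2) becomes the expansion of $\prod\operatorname{sgn}$ over matchings. This is the identity for Fourier coefficients behind the skew-symmetric delta-function of [Ner].

**2.3. Discrete series constants.** Let $Q$ be a reduced root system with Weyl group $W$, acting on the real span of its coroots. Suppose $-1\in W$. The constants $\bar c_Q(X,\lambda)$ are defined for regular $X$ and regular linear forms $\lambda$. They are uniquely determined by the following properties ([GKM], §3).

A°. $\bar c_\varnothing=1$.

B°. $\bar c_Q(X,\lambda)$ depends only on the chambers of $X$ and $\lambda$, and it vanishes if $\lambda(X)>0$.

C°. Let $X,X'$ lie in adjacent chambers separated by a wall $Y$, and let $X''$ be an interior point of their common face. Let $Q_Y$ be the set of roots whose coroots lie in $Y$. Then
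$$\bar c_Q(X,\lambda)+\bar c_Q(X',\lambda)=2\,\bar c_{Q_Y}(X'',\lambda|_Y).$$

Call $X$ *generic* if it lies on no wall and on no hyperplane spanned by coroots. For any $Q$, generic $X$, and regular $\lambda$, set
$$\Sigma_Q(X,\lambda)=\sum_A\sigma(A,X)\prod_{\alpha\in A}\frac{\operatorname{sgn}\lambda_\alpha-\operatorname{sgn}X_\alpha}2 .$$
The next lemma is a dual form of a formula from [GKM]. We give a proof in order to fix the signs.

**Lemma 2.2.** *If $-1\in W$, then $\bar c_Q=(-1)^{q(Q)}\Sigma_Q$. Otherwise $\Sigma_Q=0$.*

*Proof.* We use induction on the rank, the case of rank zero being trivial. A summand of $\Sigma_Q$ is nonzero only if all $\lambda_\alpha X_\alpha<0$. So $\Sigma_Q=0$ when $\lambda(X)>0$.

The signs $\sigma(A,X)$ change simultaneously when $X$ crosses a wall. Let $\Sigma^0$ be the same sum with these signs frozen at one point. It can jump only on a hyperplane $Y$ spanned by coroots. Take $X,X'$ on opposite sides of $Y$, close to a generic point $X''\in Y$, and freeze the signs at $X$. Let $U$ be the set of roots whose coroots lie strictly on the same side of $Y$ as $X$.

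The summand for $A$ can jump only if $A$ contains a base of $Q_Y$. Each base of $Q_Y$ extends to exactly two bases of $Q$, obtained by adding $U$ or $-U$ to its positive system. The extra factor in the product has jump $-1$ in the first case and $+1$ in the second. Therefore
$$\Sigma^0(X)-\Sigma^0(X')=-\bigl(1-(-1)^{|U|}\bigr)\prod_{\alpha\in U}\operatorname{sgn}\alpha(X)\cdot\Sigma_{Q_Y}(X'',\lambda|_Y). \tag{2.3}$$

By induction this vanishes unless the Weyl group of $Q_Y$ contains an element $w$ equal to $-1$ on $Y$. Suppose it does. Then $w$ is an involution of $U$, and its only possible fixed point is a root normal to $Y$. Such a root exists if and only if the reflection $-w$ lies in $W$, that is, if and only if $-1\in W$.

If $-1\notin W$, then $|U|$ is even and (2.3) vanishes. So $\Sigma^0$ is constant in $X$, and hence zero.

If $-1\in W$, then $Y$ is a wall and $|U|=2h+1$. Conversely, every wall arises in this way, with $w$ equal to minus its reflection. The normal root in $U$ is positive at $X$. The other roots form $h$ pairs $\alpha,w\alpha$ with opposite signs at $X$. Thus (2.3) reads
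$$\Sigma_Q(X,\lambda)+\Sigma_Q(X',\lambda)=2(-1)^{h+1}\Sigma_{Q_Y}(X'',\lambda|_Y).$$
Since $q(Q)-q(Q_Y)=h+1$, the function $(-1)^{q(Q)}\Sigma_Q$ satisfies A°–C°. $\square$

**2.4. One-dimensional integrals.** For an integer $k\ne0$ and a real $X\neq0$, the residue theorem gives
$$\oint_{|s|=e^{-X}}\frac{s^k\,ds}{2\pi i(s-1)}=\frac{\operatorname{sgn}k-\operatorname{sgn}X}2. \tag{2.4}$$

Schwartz functions on $\mathbb R^\times$, and on tori, are always understood in logarithmic coordinates.

**Lemma 2.3.** *Let $f=x\partial_xf_1$, where $f_1$ is a Schwartz function on $\mathbb R^\times$. Then*
$$\int_{\mathbb R}\frac{f(xs)\,ds}{2\pi i(s-1-i0)}$$
*is a Schwartz function of $x$. Its Fourier coefficient at a character $\eta$ with $d\eta=i\nu$ is that of $f$ multiplied by $(1+u^{-1})^{-1}$, where $u=\eta(-1)e^{\pi\nu}$. The same holds in the presence of additional variables.*

*Proof.* With respect to $d^\times s$ the kernel is $|s|/(2\pi i(s-1-i0))$. Its derivative in $\log|s|$ decays exponentially at all ends. Convolution with this derivative preserves the Schwartz space, and its Mellin transform is holomorphic in the strip $|\operatorname{Re}a|<1$. So it suffices to integrate the kernel against $\operatorname{sgn}(s)^e|s|^a$ for $-1<\operatorname{Re}a<0$.

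Write
$$\operatorname{sgn}(s)^e|s|^a=c\,(s+i0)^a+(1-c)(s-i0)^a,\qquad ce^{i\pi a}+(1-c)e^{-i\pi a}=(-1)^e .$$
By Cauchy's theorem the integral equals $c$. Solving for $c$, we get $c=u/(1+u)$ with $u=(-1)^ee^{-i\pi a}$. It remains to put $a=i\nu$. $\square$

Consequently, on the same functions, the operator
$$Hf(x)=\frac1{\pi i}\,\mathrm{p.v.}\!\int_{\mathbb R} f(xs)\frac{ds}{s-1} \tag{2.5}$$
has multiplier $(u-1)/(u+1)$.

## 3. Characters and the Plancherel measure

Everything in this section is known.

**3.1. Induced characters.** The Weyl group $W_I$ of $I$ acts on $T^*$ by $w\cdot\chi=(w\chi)e^{w\delta-\delta}$. Orbits on which $\lambda_\alpha\ne0$ for all $\alpha\in I$ correspond to discrete series L-packets of $M$, see [Lan].

Let $\Theta^M_\chi$ be the sum of the characters in such a packet, and let $\Theta_\chi$ be the unitarily induced character of $G$. For strongly regular $t$ (see [Kn], Ch. X),
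$$\Theta_\chi(t)=\sum_{g\in G/M:\ g^{-1}tg\in M}|D_{G/M}(g^{-1}tg)|^{-1/2}\,\Theta^M_\chi(g^{-1}tg). \tag{3.1}$$

**3.2. The Plancherel formula.** For $\beta\in R$ write
$$\lambda_\beta=i\nu_\beta,\qquad u_\beta=\eta_\beta(-1)e^{\pi\nu_\beta},\qquad\tau_\beta=\frac{u_\beta-1}{u_\beta+1}.$$
Thus $\tau_\beta$ is $\tanh(\pi\nu_\beta/2)$ or $\coth(\pi\nu_\beta/2)$. Put
$$p(\chi)=\prod_{\alpha\in\Phi^+}\frac{|\lambda_\alpha|}{2\pi}\prod_{\beta\in R^+}|\tau_\beta| .$$
This is the absolute value of the $\gamma$-factor at $0$ of $\phi_\chi$ acting on $\widehat{\mathfrak g}/\widehat{\mathfrak t}$.

By Harish-Chandra's theorem [HC], each $T$ has a Haar measure such that, for all $\mu$,
$$\langle K_\mu,f\rangle=\sum_M\frac1{|W(M)|\,|W_I|}\int_{T^*}\mu_T(\chi)\,\Theta_\chi(f)\,p(\chi)\,d\chi. \tag{3.2}$$
The sum is over conjugacy classes of cuspidal Levi subgroups, and $W(M)=\mathrm{Norm}_G(M)/M$.

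For the expression of the density through $\phi_\chi$, see [Art], §3, and [HII]. The normalizing constants are explicit, see [HC], [HII]. Their values play no role in our proofs.

**3.3. Discrete series characters.** We use the following statements from [GKM], §4. Let $t\in M$ be regular. If $M$ is not active, then $\Theta_\chi^M(t)=0$.

Let $M$ be active. Consider the roots of $M$ that are real for the torus containing $t$ and are positive at $t$. Their coroots span the split part of this torus modulo the center of $M$, and their Weyl group contains $-1$ on this span.

For almost all $t$ these roots correspond exactly to the set $Q$ of Subsection 1.7, and $X$ is generic in the sense of Subsection 2.3. We call $t$ *generic* if this holds for every active $M$. Then
$$\Theta^M_\chi(t)=\frac{(-1)^{q(M)}}{\Delta_I(\tilde t)}\sum_{w\in W_I}\sigma(w\lambda)\,\bar c_Q(X,w\lambda)\,(w\cdot\chi)(\tilde t). \tag{3.3}$$
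Here $\sigma(\lambda)=\prod_{\alpha\in I^+}\operatorname{sgn}\lambda_\alpha$, and characters are continued by $\chi(t_0\exp X)=\chi(t_0)e^{d\chi(X)}$.

For $\mathrm{GL}(2,\mathbb R)$ in the customary parametrization, let $\chi(e^{i\theta})=e^{ik\theta}$ with $k\ne0$. The character vanishes on elements with negative determinant. On elements with eigenvalues $z,\bar z$, and on elements with real eigenvalues $\sqrt d\,s_0^{\pm1}$, $|s_0|>1$, it equals respectively
$$-\operatorname{sgn}k\cdot|z|\,\frac{\chi(z)-\chi(\bar z)}{z-\bar z},\qquad\qquad \chi(\sqrt d)\,\frac{2s_0^{-|k|}}{s_0-s_0^{-1}}. \tag{3.4}$$

## 4. Calculations

Except in Subsection 4.3, the multiplier is rapid.

**4.1. Removing the Vandermonde.** Let $D_G$ be the Weyl discriminant. By (3.1), (3.3) and B°, the functions $|D_G|^{1/2}\Theta_\chi$ are bounded uniformly in $\chi$. The function $|D_G|^{-1/2}$ is locally integrable, and $p$ has polynomial growth. So we may integrate the characters in (3.2) pointwise, and $K_\mu$ is locally integrable.

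In (3.1), each conjugate of $M$ containing $t$ arises from $|W(M)|$ cosets. After integration in $\chi$ they give equal contributions, because $\mu$ and the Plancherel measure are $W(M)$-invariant. Hence
$$K_\mu(t)=\sum_{M\ni t}\frac{K_M(t)}{|D_{G/M}(t)|^{1/2}},\qquad K_M(t)=\frac1{|W_I|}\int_{T^*}\mu_T(\chi)\,p(\chi)\,\Theta^M_\chi(t)\,d\chi. \tag{4.1}$$

Put $v(\chi)=\prod_{\alpha\in\Phi^+}\lambda_\alpha/(2\pi i)$, so that $F_T=\int\mu_T\,v\,\chi\,d\chi$. We compare $v$ with $p$ factor by factor.

- For $\alpha\in I^+$, the number $\lambda_\alpha$ is an integer.
- For $\beta\in R^+$, we have $\lambda_\beta\tau_\beta=i|\lambda_\beta\tau_\beta|$.
- The positive complex roots form pairs $\alpha,\bar\alpha$, and $\lambda_\alpha\lambda_{\bar\alpha}=i^2|\lambda_\alpha|^2$.

Therefore
$$p(\chi)=i^{|I^+|}\,\sigma(\lambda)\,v(\chi)\prod_{\beta\in R^+}\tau_\beta. \tag{4.2}$$

**4.2. Proof of Theorem 1.1.a.** Substitute (3.3) into (4.1). The measure $\mu_Tp\,d\chi$ is $W_I$-invariant, so all $w$ contribute equally. By (4.2) the signs $\sigma(\lambda)$ cancel, and we get
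$$K_M(t)=\frac{(-1)^{q(M)}i^{|I^+|}}{\Delta_I(\tilde t)}\int_{T^*}\mu_T\,v\cdot\bar c_Q(X,\lambda)\prod_{\beta\in R^+}\tau_\beta\cdot\chi(\tilde t)\,d\chi. \tag{4.3}$$
Characters with $\lambda_\alpha=0$ for some $\alpha\in I$ do not contribute, since $v$ vanishes on them.

The bracket relations in $\widehat{\mathfrak g}$ show that $\eta_{-\beta}=\eta_\beta^{-1}$. They also show that $\eta_{\beta''}=\eta_\beta\eta_{\beta'}$ whenever $\beta''^\vee=\beta^\vee+\beta'^\vee$. So $\beta^\vee\mapsto u_\beta$ extends to a homomorphism of the coroot lattice of $R$, and Lemma 2.1 applies. Together with Lemma 2.2 it gives
$$\bar c_Q(X,\lambda)\prod_{\beta\in R^+}\tau_\beta=(-1)^{q(Q)}\sum_{A,B}\sigma(A,X)\sigma(B)\prod_{\alpha\in A}\frac{\operatorname{sgn}\lambda_\alpha-\operatorname{sgn}X_\alpha}2\prod_{\beta\in B}\frac1{1+u_\beta^{-1}}. \tag{4.4}$$

Now we evaluate $C_{A,B}F_T$. For real $\beta$ we have $\langle\delta,\beta^\vee\rangle=0$. Hence $F_T$ is $\prod_{\beta\in B}\partial_\beta$ applied to a Schwartz function. So Lemma 2.3 can be applied successively along the coroots $\beta^\vee$, $\beta\in B$, with the twists $\omega_\beta$. These integrations produce the Schwartz function on $T$ with Fourier coefficients
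$$\mu_T\,v\prod_{\beta\in B}(1+u_\beta^{-1})^{-1}.$$

The remaining integrals are over circles, and they commute with the absolutely convergent integral over $T^*$. We have
$$\chi\Bigl(\tilde t\prod_{\alpha\in A}\alpha^\vee(s_\alpha)\Bigr)\prod_{\alpha\in A}\omega_\alpha(s_\alpha)=\chi(\tilde t)\prod_{\alpha\in A}s_\alpha^{\lambda_\alpha}.$$
By (2.4), integration over the circles produces the first product in (4.4).

Thus the term of (4.3) indexed by $(A,B)$ is $C_{A,B}F_T(\tilde t)$ with the coefficient stated in (1.5). $\square$

**4.3. Proof of Theorem 1.1.b.** For $f\in C_c^\infty(G)$, the function $\Theta_\chi(f)$ decreases faster than any power of $\|\lambda\|$. By dominated convergence in (3.2), the kernels of $\mu e^{-\varepsilon\|\lambda\|^2}$ tend to $K_\mu$. It remains to check the statements of Subsection 1.6.

By inductivity of $\gamma$-factors, the multiplier (1.2) on $T^*$ equals $i^a$ times the product of the Tate factors $\gamma(\frac12,\eta)$, where $\eta$ ranges over the components of $\omega\cdot(\chi\circ\rho_T)$. Each Tate factor has modulus one. Its logarithmic derivatives of all orders grow at most polynomially. So the multiplier is moderate.

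Let $\varphi_\varepsilon$ be the Gaussian approximate identity at $1$, on $\mathbb R$ or $\mathbb C$, whose Fourier transform is $\psi(\operatorname{tr}e)\exp(-\varepsilon e\bar e)$. Tate's functional equation gives
$$\int\psi(\operatorname{tr}e)\exp(-\varepsilon e\bar e)\,\eta(e)^{-1}|e|^{1/2}d^\times e=\gamma(\tfrac12,\eta)\int\varphi_\varepsilon(e)\,\eta(e)|e|^{-1/2}de .$$
The last integral is bounded uniformly in $\eta$ and small $\varepsilon$, and it tends to $1$. Expanding $f$ in characters of $T$, we obtain (1.3). $\square$

**4.4. Rank one.** For a quadratic polynomial with real roots, write $\mathcal H=\mathcal H^e+\mathcal H^s$. The two terms are the parts of (1.7) over $y'^2<4d$ and over $y'^2>4d$. For a polynomial with non-real roots set $\mathcal H^e=\mathcal H$ and $\mathcal H^s=0$.

If $f(x_1,x_2)$ is a skew-symmetric function of the roots, then $f/(x_1-x_2)$ is a function of the polynomial.

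**Lemma 4.1.** *a) Let $\chi$ be a unitary character of $\mathbb C^\times$ with $k\neq0$, and let $f=\frac12(\chi(z)-\chi(\bar z))$. Then on regular elements of $\mathrm{GL}(2,\mathbb R)$*
$$-\tfrac12\operatorname{sgn}k\cdot\Theta_\chi=|d|^{1/2}\,\mathcal H^e\Bigl[\frac f{z-\bar z}\Bigr].$$

*b) Let $f$ be a skew-symmetric function on $(\mathbb R^\times)^2$, obtained by applying $x_1\partial_{x_1}-x_2\partial_{x_2}$ to a Schwartz function. Let $H$ be the operator (2.5) along $(x_1s,x_2s^{-1})$. Then*
$$Hf=|x_1-x_2|\;\mathcal H^s\Bigl[\frac f{x_1-x_2}\Bigr].$$

*Proof.* By scaling we may assume $d=\pm1$.

a) For non-real roots this is the first formula of (3.4). For $d=-1$ both sides vanish.

Let $d=1$ and $y=s_0+s_0^{-1}$ with $|s_0|>1$. Then $w_1(y)=s_0-s_0^{-1}$. For $y'=2\cos\theta$, $0<\theta<\pi$, we have $w_1(y')=2i\sin\theta$ and $f=i\sin k\theta$. The expansion
$$\frac{\sin\theta}{y-2\cos\theta}=\sum_{l\ge1}s_0^{-l}\sin l\theta$$
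gives
$$\frac1{\pi i}\int_{-2}^2\frac{i\sin k\theta\,dy'}{y'-y}=-\operatorname{sgn}k\cdot s_0^{-|k|}.$$
Dividing by $w_1(y)$ and comparing with (3.4), we get the statement.

b) The multiplier of $H$ is skew-symmetric, so $Hf$ is symmetric. Write the roots as $(s,d/s)$ and regard $f$ as a function of $s$. Then
$$Hf(s_0)=\frac{\operatorname{sgn}s_0}{\pi i}\,\mathrm{p.v.}\!\int_{\mathbb R}\frac{f(s)\,ds}{s-s_0}.$$

Let $d=1$ and $|s_0|>1$. Using $f(1/s)=-f(s)$, we fold the integral onto $|s|>1$. For $y'=s+s^{-1}$ the resulting kernel is
$$\Bigl(\frac1{s-s_0}+\frac1{s(ss_0-1)}\Bigr)ds=\frac{dy'}{y'-y}.$$
Since $w_1(y')=s-s^{-1}$, and $w_1(y)$ has the sign of $s_0$, the statement follows.

Let $d=-1$ and $s_0>0$. Using $f(-1/s)=-f(s)$, we fold the integral onto $s>0$. As $f$ is a derivative, $\int_0^\infty f\,ds/s=0$, so we may subtract $1/s$ from the kernel. For $y'=s-s^{-1}$ we get
$$\Bigl(\frac1{s-s_0}+\frac1{s(1+ss_0)}-\frac1s\Bigr)ds=\frac{s_0+s_0^{-1}}{s+s^{-1}}\,\frac{dy'}{y'-y}.$$
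Here $x_1-x_2=s+s^{-1}$, and the statement follows again. $\square$

**4.5. Proof of Theorem 1.2.** We use (4.1) with $t=g$. A cuspidal Levi subgroup $M\ni g$ is a decomposition of $\mathbb R^n$ into $g$-invariant planes and lines. Equivalently, it is a choice of pairwise coprime quadratic factors $P_1,\dots,P_r$ of $P$, including all the irreducible quadratic factors. Denote their constant terms by $d_j$. The other roots $x_{2r+1},\dots,x_n$ are real.

Set
$$F=i^{-r}\int_{T_r^*}\mu\,v\,\chi\,d\chi=|\det x|^{-(n-1)/2}\,V(x)\,N .$$
This function is skew-symmetric under each transposition $z_j\leftrightarrow\bar z_j$ and under permutations of the real variables.

We have $|W_I|=2^r$, and (4.2) becomes
$$p=\prod_{j\le r}(-\operatorname{sgn}k_j)\cdot i^{-r}v\cdot\prod_{2r<a<b}\frac{u_a-u_b}{u_a+u_b},\qquad u_a=\eta_a(-1)e^{\pi\nu_a},$$
where $d\eta_a=i\nu_a$. Apply Lemma 4.1.a to each of the $r$ blocks, and expand the last product by (2.2). We obtain
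$$K_M(g)=\prod_{j\le r}|d_j|^{1/2}\;\mathcal H^e_1\cdots\mathcal H^e_r\Bigl[\prod_{j\le r}(z_j-\bar z_j)^{-1}\sum_\zeta(-1)^\zeta\prod_{\{a<b\}\in\zeta}H_{ab}\,F\Bigr]. \tag{4.5}$$
Here $\zeta$ ranges over matchings of $\{2r+1,\dots,n\}$, and $H_{ab}$ is the operator $H$ in the variables $x_a,x_b$. The function $F$ is a derivative in all these pairs simultaneously, so Lemma 4.1.b applies to each $H_{ab}$ in turn.

A matching $\zeta$ completes $P_1,\dots,P_r$ to a factorization $P_1\cdots P_mL$. The sign $(-1)^\zeta$ is exactly the sign needed to rearrange the arguments of $F$ pair by pair. Therefore
$$(-1)^\zeta F=|\det x|^{-(n-1)/2}\prod_{j\le r}(z_j-\bar z_j)\prod_{\{a<b\}\in\zeta}(x_a-x_b)\cdot\operatorname{Res}\cdot N .$$
On the other hand,
$$|D_{G/M}(g)|^{1/2}=|\det g|^{-(n-1)/2}\prod_{j\le r}|d_j|^{1/2}\prod_{\{a<b\}\in\zeta}|x_a-x_b|\cdot|\operatorname{Res}| .$$
The determinant is constant in all our integrations. So (4.5) and Lemma 4.1.b give
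$$\frac{K_M(g)}{|D_{G/M}(g)|^{1/2}}=\sum_\zeta\frac1{|\operatorname{Res}|}\;\mathcal H^e_1\cdots\mathcal H^e_r\,\mathcal H^s_{r+1}\cdots\mathcal H^s_m\bigl[\operatorname{Res}\cdot N\bigr].$$

A pair $(M,\zeta)$ is the same as a factorization of $P$ in which every quadratic factor is marked $e$ or $s$, the irreducible ones being marked $e$. Summing over the marks replaces each operator by $\mathcal H^e_j+\mathcal H^s_j=\mathcal H_j$. This is (1.8). The passage to moderate multipliers is the same as in Subsection 4.3. $\square$
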